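\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks,breaklinks]{hyperref}

\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\ch}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Db}{\mathbf{D}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Rb}{\mathbf{R}}
\newcommand{\Wb}{\mathbf{W}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\Zb}{\mathbf{Z}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\del}{\delta}
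\newcommand{\ep}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lim}{Lim}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title[Relative mixing and a question of Ornstein]
{On the mixing properties of relative products and a question of Ornstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer negatively a question of Ornstein: a Bernoulli shift which is
weakly mixing relative to a factor is always mixing relative to it.
In fact this holds for every mixing transformation.
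We also answer a question of Glasner, Thouvenot and Weiss by showing that
the relative product of a K-system with itself, over any factor, is K as soon
as it is ergodic. More generally, a weakly mixing relative product of
two mixing systems is mixing, and a weakly mixing relative product of two
K-systems is K. These results come from one structure theorem. If the
self-joinings of a factor of a relative product have no nontrivial common factor with either
of the two systems, then it is a factor of an affine transformation of a compact group.
\end{abstract}

\keywords{relative mixing, relative weak mixing, relative products, Bernoulli systems,
K-systems, Pinsker factor, matrix distributions}

\subjclass[2020]{37A25, 37A05, 37A35, 37A15}


\maketitle

\tableofcontents

\section*{Introduction}

In \cite[Section 6]{GTW} Glasner, Thouvenot and Weiss record two open questions
about the way a factor can sit inside a Bernoulli shift. The first, an old question of
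D.~Ornstein, asks whether a Bernoulli shift can be weakly mixing relative to a factor without
being mixing relative to it. The second asks whether the relative product of a Bernoulli shift
with itself, over a factor of full entropy, can be ergodic and still fail to be K.
They prove that neither phenomenon occurs for a generic extension.
We show that neither occurs at all, and that the Bernoulli property is not needed:

\begin{quote}
\emph{Let $\Xb \to \Yb$ be a relatively weakly mixing extension of measure preserving transformations.
If $\Xb$ is mixing, then the extension is relatively mixing.
If $\Xb$ is K, then $\Xb \times_{\Yb} \Xb$ is K.}
\end{quote}

A \emph{system} $\Xb = (X,\Xcal,\mu,T)$ is a measure preserving action $(T^\ga)_{\ga\in\Ga}$
of a countably infinite abelian group $\Ga$ on a standard probability space.
The main case is $\Ga=\Z$, where we speak of a \emph{transformation}.
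Systems need not be ergodic, and atoms are allowed. We write $T^\ga f = f\circ T^\ga$, and we identify
factors with invariant $\sig$-algebras modulo null sets. The Pinsker factor of a transformation
$\Xb$ is denoted by $\Pi(\Xb)$, and $\Xb$ is K when $\Pi(\Xb)$ is trivial.
Compact groups are metrizable and carry their Haar probability measure.

\begin{defns}
Let $\Xb\to\Yb$ and $\Xb'\to\Yb$ be factor maps, with disintegrations
$\mu=\int\mu_y\,d\nu(y)$ and $\mu'=\int\mu'_y\,d\nu(y)$.
\begin{enumerate}
\item
The \emph{relative product} $\Xb\times_\Yb\Xb'$ is the diagonal action on $X\times X'$
with the measure $\la=\int\mu_y\times\mu'_y\,d\nu(y)$.
\item
The extension $\Xb\to\Yb$ is \emph{relatively weakly mixing} if $\Xb\times_\Yb\Xb$, formed with the
same factor map on both sides, is ergodic.
\item
It is \emph{relatively mixing} if for all $f,g\in L_\infty(\mu)$
$$
\lim_{\ga\to\infty}
\|\E(T^\ga f\cdot g\mid\Ycal)-\E(T^\ga f\mid\Ycal)\,\E(g\mid\Ycal)\|_2=0 .
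$$
This is the definition used in \cite{GTW}. Mixing and relative mixing \emph{along a sequence}
$\ga_k\to\infty$ are defined by restricting the limit to that sequence.
\item
A system $\Xb$ is \emph{foreign} to a system $\Zb$ if no nontrivial factor of $\Xb$ is
isomorphic to a factor of a countable self-joining of $\Zb$. For instance, a K-system is foreign to every
transformation of zero entropy.
\item
An \emph{affine transformation} of a compact group $G$ is a map $g\mapsto a\,\al(g)\,b$, where
$a,b\in G$ and $\al$ is a continuous automorphism of $G$.
\end{enumerate}
\end{defns}

The earlier work closest to ours is the following.

\begin{enumerate}
\item[(i)]
The relative theory of Bernoulli shifts began with Thouvenot \cite{Th}.
Ornstein \cite{O} found a factor over which a Bernoulli shift is relatively K but not relatively Bernoulli,
and Hoffman \cite{Ho} realized relative versions of many other classical counterexamples inside Bernoulli shifts.
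By our result, the weakly mixing transformations which are not mixing have no such relative version.
\item[(ii)]
When the base transformation is allowed to vary, a generic extension is relatively weakly mixing
and not relatively mixing (Schnurr \cite{S}; see also \cite{G-W}). Over a fixed K-system of finite entropy,
a generic extension is relatively mixing and its relative square is K \cite{GTW}.
For further properties of generic extensions see \cite{AGTW}.
\item[(iii)]
A weakly mixing compact group extension of a K-system is K (Thomas \cite{T}, who also allows a twist by a
group automorphism), and a weakly mixing isometric extension of a mixing system is mixing
(Rudolph \cite{Ru-85}). We prove the corresponding statements for relative products, where no compact group
is given in advance.
\item[(iv)]
The Pinsker factor of $\Xb\times_\Yb\Xb'$ \emph{relative to $\Yb$} is described in \cite{GTW-00}.
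This says nothing about the absolute Pinsker factor when $\Yb$ has full entropy.
The use of infinite relative products to produce common factors comes from \cite{GTW-00} and \cite{LPT}.
\item[(v)]
We rely on two further known tools. One is Vershik's classification of measurable functions of two
variables by their matrix distributions \cite{V}, with the compactness of their symmetry groups
\cite{V-H}; for the parallel theory of graphons see \cite{BCL}, \cite{L-S10}, \cite{L-S15}.
The other is Parreau's construction, in any non-mixing system, of a nontrivial factor disjoint from all
mixing systems; see \cite[Theorem 11]{L} and \cite{FMZ}. We include proofs of the forms that we need.
\end{enumerate}

Section \ref{kernels} contains the facts on functions of two variables.
In Section \ref{affine} we prove the structure theorem (Theorem \ref{thm-affine}): if $\Zb$ is a factor of
$\Xb\times_\Yb\Xb'$, and both $\Xb$ and $\Xb'$ are foreign to $\Zb$, then $\Zb$ comes from affine transformations
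of a compact group. The idea is that over each $y\in Y$ the factor map is a function of two independent
variables. The isomorphism type of this function can be read from a self-joining of $\Zb$, so it does not
depend on $y$. The dynamics must then normalize the compact symmetry group of the function,
and a similar argument shows that this group is transitive in each variable.

In Section \ref{mixing} we apply the structure theorem to Parreau's factor, and show that a weakly mixing
relative product of mixing transformations is mixing (Theorem \ref{thm-mix}). This answers
Ornstein's question (Theorem \ref{thm-Orn}). In Section \ref{Ksec} we apply it to the Pinsker factor. We show that
over a K base the Pinsker factor of an ergodic relative product is a distal extension of
$\Pi(\Xb)\vee\Pi(\Xb')$ (Theorem \ref{thm-Pinsker}), which answers the second question (Theorem \ref{thm-K}).
Finally, Section \ref{examples} shows the limits of these results. Every affine transformation occurs in
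a relative product, the answer to Ornstein's question is different for $\Z^2$, and K cannot be replaced by Bernoulli.

\medskip

We take two facts from the Furstenberg--Zimmer theory; see \cite[Chapters 9 and 10]{G}.
\begin{enumerate}
\item[(F1)]
If $\Xb\to\Yb$ is relatively weakly mixing and $\Xb'$ is an ergodic extension of $\Yb$, then
$\Xb\times_\Yb\Xb'$ is ergodic.
\item[(F2)]
A factor map of ergodic systems $\Xb\to\Yb$ decomposes as $\Xb\to\Yb_{rd}\to\Yb$, where
$\Xb\to\Yb_{rd}$ is relatively weakly mixing and $\Yb_{rd}\to\Yb$ is distal, that is, a possibly transfinite
tower of isometric extensions.
\end{enumerate}
The first of these has the following consequence.
\begin{enumerate}
\item[(F3)]
If $\Xb$ is weakly mixing and $\Xb\to\Yb$ is relatively weakly mixing, then $\Xb\times_\Yb\Xb$ is weakly mixing.
\end{enumerate}
Indeed, for every ergodic $\Eb$ the system $(\Xb\times_\Yb\Xb)\times\Eb=\Xb\times_\Yb(\Xb\times\Eb)$ is ergodic by (F1).

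\section{Some facts about functions of two variables}\label{kernels}

There is no dynamics in this section. Its results are due to Vershik \cite{V} and to Vershik and Hab\"ock \cite{V-H}.
The metric models are like those of Lov\'asz and Szegedy \cite{L-S10}.

\begin{defns}
A \emph{kernel} is a Borel function $F:U\times V\to[0,1]$, where $(U,m_U)$ and $(V,m_V)$ are standard probability spaces.
\begin{enumerate}
\item
$F$ is \emph{pure} if the maps $u\mapsto F(u,\cdot)\in L_2(m_V)$ and $v\mapsto F(\cdot,v)\in L_2(m_U)$ are one-to-one
on sets of full measure.
\item
$F$ is in \emph{metric form} if $U$ and $V$ are complete separable metric spaces, $m_U$ and $m_V$ have full support, and
$$
d(u,u')=\|F(u,\cdot)-F(u',\cdot)\|_2,\qquad d(v,v')=\|F(\cdot,v)-F(\cdot,v')\|_2
$$
for all $u,u'$ and $v,v'$ in suitable subsets of full measure of $U$ and $V$. Such a kernel is pure.
\item
An \emph{isomorphism} from $F$ to a kernel $F':U'\times V'\to[0,1]$ is a map $S=\phi\times\psi$, where
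$\phi:U\to U'$ and $\psi:V\to V'$ are isomorphisms of measure spaces (mod $0$), such that $F'\circ S=F$ a.e.
The isomorphisms from $F$ to itself form a closed subgroup $\Aut(F)$ of the Polish group $\Aut(m_U)\times\Aut(m_V)$.
\item
Let $\Omega_F=U^\N\times V^\N$ with the product measure. For $\om=((u_i),(v_j))$ in $\Omega_F$ put
$$
M_F(\om)=\big(F(u_i,v_j)\big)_{i,j\ge1}\in[0,1]^{\N\times\N}.
$$
The law $\rho_F$ of $M_F$ is the \emph{matrix distribution} of $F$.
\end{enumerate}
\end{defns}

\begin{lem}\label{model}
For every kernel $F$ there are a kernel $\bar F:\bar U\times\bar V\to[0,1]$ in metric form and measure preserving maps
$r:U\to\bar U$, $c:V\to\bar V$, with $F=\bar F\circ(r\times c)$ a.e.
In particular $\rho_F=\rho_{\bar F}$. If $F$ is pure then $r\times c$ is an isomorphism.
\end{lem}

\begin{proof}
Put $r(u)=F(u,\cdot)$ and $c(v)=F(\cdot,v)$. Let $\bar U\subset L_2(m_V)$ and $\bar V\subset L_2(m_U)$ be
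the supports of $r_*m_U$ and $c_*m_V$, equipped with these measures and with the $L_2$ metrics.
If $(e_n)$ is an orthonormal basis of $L_2(m_V)$, then $F(u,v)=\sum_n\langle r(u),e_n\rangle e_n(v)$ in $L_2$.
So $F$ is fixed by the conditional expectation given $(r(u),v)$. In the same way it is fixed by the conditional expectation
given $(u,c(v))$. The product of these two operators is the conditional expectation given $(r(u),c(v))$, and hence
$F=\bar F\circ(r\times c)$ a.e.\ for a kernel $\bar F$.

For a.e.\ $\bar u\in\bar U$ we have $\bar F(\bar u,c(\cdot))=\bar u$ in $L_2(m_V)$, and symmetrically for $\bar V$.
Thus $\bar F$ is in metric form. If $F$ is pure, $r$ and $c$ are one-to-one mod $0$.
\end{proof}

\begin{lem}\label{compact}
If $F$ is in metric form then $\Aut(F)$ is compact. Each of its elements is represented by a unique pair of
surjective isometries, and the resulting actions of $\Aut(F)$ on $U$ and on $V$ are continuous.
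\end{lem}

\begin{proof}
Let $I(U)$ be the group of measure preserving surjective isometries of $U$, with the topology of pointwise convergence.
For $u\in U$ and $\ep>0$, the $\ep$-balls centered at points of the orbit $I(U)u$ all have the same positive measure.
So each orbit is totally bounded. A pointwise limit of elements of $I(U)$ is a measure preserving isometric embedding.
Its image is closed and has full measure, so it is onto. By the Arzel\`a--Ascoli theorem $I(U)$ is compact.
The natural map $I(U)\to\Aut(m_U)$ is continuous, and it is one-to-one since $m_U$ has full support. It is therefore
a homeomorphism onto its image. The same holds for $V$.

If $\phi\times\psi\in\Aut(F)$, then $F(\phi u,\psi(\cdot))=F(u,\cdot)$ in $L_2(m_V)$ for a.e.\ $u$.
Hence $\phi$ is an isometry between two subsets of $U$ of full measure. These are dense, so $\phi$ agrees a.e.\ with an
element of $I(U)$. Likewise for $\psi$. Thus $\Aut(F)$ is a closed subgroup of $I(U)\times I(V)$.
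\end{proof}

\begin{lem}\label{typical}
To each kernel $F$ in metric form one can assign a set $\Omega_F^0\subset\Omega_F$ of full measure so that the following holds.
If $\om\in\Omega^0_F$, $\om'\in\Omega^0_{F'}$ and $M_F(\om)=M_{F'}(\om')$, then there is an isomorphism
$\phi\times\psi$ from $F$ to $F'$, where $\phi$ and $\psi$ are surjective isometries, such that
$\phi u_i=u'_i$ and $\psi v_j=v'_j$ for all $i,j$.
\end{lem}

\begin{proof}
Choose continuous functions $C_n:U\times V\to[0,1]$ with $\|F-C_n\|_1\to0$. Let $\Omega_F^0$ consist of those $\om$ for which:
\begin{enumerate}
\item[(a)]
$d(u_i,u_k)^2=\lim_N\frac1N\sum_{j\le N}|F(u_i,v_j)-F(u_k,v_j)|^2$ for all $i,k$, and the symmetric formula holds
for the distances $d(v_j,v_l)$;
\item[(b)]
the measures $\frac1N\sum_{i\le N}\del_{(u_i,v_i)}$ converge weakly to $m_U\times m_V$;
\item[(c)]
$\frac1N\sum_{i\le N}|F-C_n|(u_i,v_i)\to\|F-C_n\|_1$ for every $n$.
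\end{enumerate}
By the strong law of large numbers this set has full measure.

Suppose $M_F(\om)=M_{F'}(\om')$. By (a) the correspondence $u_i\mapsto u_i'$ preserves distances, and by (b)
both sequences are dense. So it extends to a surjective isometry $\phi:U\to U'$, which is measure preserving by (b).
Define $\psi$ in the same way, and let $S=\phi\times\psi$. Let $C_n'$ be the functions chosen for $F'$.
Since $F(u_i,v_i)=F'(u'_i,v'_i)$,
$$
|C_n-C_n'\circ S|(u_i,v_i)\le|C_n-F|(u_i,v_i)+|F'-C'_n|(u'_i,v'_i).
$$
We average over $i$, using (b) on the left and (c) on the right, and get
$$
\|C_n-C'_n\circ S\|_1\le\|C_n-F\|_1+\|F'-C'_n\|_1 .
$$
Letting $n\to\infty$ gives $F=F'\circ S$ a.e.
\end{proof}

\begin{prop}\label{Vershik}
\begin{enumerate}
\item
Pure kernels with the same matrix distribution are isomorphic.
\item
Let $F$ be in metric form, and let $h$ be a bounded $\Aut(F)$-invariant Borel function on $U$.
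Then there is a bounded Borel function $\Psi$ on $[0,1]^{\N\times\N}$ with $h(u_1)=\Psi(M_F(\om))$ for a.e.\ $\om$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{model} we may assume that both kernels $F,F'$ are in metric form. Disintegrate the measures on
$\Omega_F$ and $\Omega_{F'}$ over $M_F$ and $M_{F'}$. We see that almost every matrix has a preimage in
$\Omega^0_F$ and a preimage in $\Omega^0_{F'}$, and Lemma \ref{typical} applies.

(2) By Lemma \ref{typical} with $F'=F$, the function $\om\mapsto h(u_1)$ is constant on the intersection of $\Omega_F^0$
with each fiber of $M_F$. So it coincides a.e.\ with its conditional expectation given $M_F$.
\end{proof}

\section{A foreign factor of a relative product is affine}\label{affine}

Throughout this section $\Wb=\Xb\times_\Yb\Xb'$, and $\zeta:\Wb\to\Zb$ is a factor map.
We realize $\Zb$ on $Z=[0,1]$, with a Borel probability measure $\eta$ and with $\Ga$ acting by Borel bijections.
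We take $\zeta$ to be a Borel map defined on all of $X\times X'$.

\begin{thm}\label{thm-affine}
Suppose that $\Xb$ and $\Xb'$ are foreign to $\Zb$. Then there are a compact group $G$, a measure preserving map
$f:G\to Z$, and affine transformations
$$
A_\ga(g)=a_\ga^{-1}\,\al_\ga(g)\,b_\ga\qquad(\ga\in\Ga)
$$
of $G$, such that $f\circ A_\ga=T^\ga\circ f$ a.e., and $\ga\mapsto\al_\ga$ is a homomorphism modulo inner automorphisms.
In particular, when $\Ga=\Z$, the system $\Zb$ is a factor of an affine transformation of a compact group.
\end{thm}

We work in the infinite relative product, that is, in the diagonal action on $X^\N\times(X')^\N$ with the measure
$$
\tilde\la=\int_Y\mu_y^\N\times(\mu'_y)^\N\,d\nu(y).
$$
On this space consider the random matrix
$$
M=\big(\zeta(x_i,x'_j)\big)_{i,j\ge1}.
$$
Each pair $(x_i,x'_j)$ has law $\la$, so the law $\rho$ of $M$ is a countable self-joining of $\Zb$.
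Let $\Mcal$ be the invariant $\sig$-algebra generated by $M$, and put
$$
\Xcal_0=\{A\in\Xcal:\{x_1\in A\}\in\Mcal\ (\mathrm{mod}\ \tilde\la)\}.
$$
This is a common factor of $\Xb$ and of the self-joining $\rho$. Define $\Xcal_0'\subset\Xcal'$ in the same way.

Most of the proof needs an assumption on $\Yb$ only. We state that part separately, since we use it again in Section \ref{Ksec}.

\begin{prop}\label{main}
Suppose that $\Yb$ is foreign to $\Zb$. Then there is a kernel $F:U\times V\to Z$ in metric form with the following
properties, where $G=\Aut(F)$.
\begin{enumerate}
\item
$\rho_F=\rho$. In particular $F$ carries $m_U\times m_V$ to $\eta$.
\item
For each $\ga\in\Ga$ there is $S_\ga=\phi_\ga\times\psi_\ga\in\Aut(m_U)\times\Aut(m_V)$ with
$F\circ S_\ga=T^\ga\circ F$ a.e. The formula $\al_\ga(g)=S_\ga gS_\ga^{-1}$ defines a continuous automorphism
of $G$, and $\ga\mapsto\al_\ga$ is a homomorphism modulo inner automorphisms.
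\item
For every bounded $G$-invariant Borel function $h$ on $U$ there is an $\Xcal_0$-measurable function $h^*$ on $X$ such that
the law of $(h(u),F(u,v))$ under $m_U\times m_V$ equals the law of $(h^*(x),\zeta(x,x'))$ under $\la$.
The symmetric statement holds for $V$ and $\Xcal_0'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $y\in Y$ regard $\zeta$ as a kernel on $(X,\mu_y)\times(X',\mu'_y)$, and let $\rho_y$ be its matrix distribution.
This is the conditional law of $M$ given $y$. Given $y$, the pairs $(x_i,x_i')$ are independent and identically distributed.
So by the ergodic theorem, for every Borel set $C$ of matrices,
$$
\rho_y(C)=\lim_{N\to\infty}\frac1N\sum_{n=1}^{N}\ch_C\big((M_{i+n,j+n})_{i,j\ge1}\big)\qquad\tilde\la\text{-a.e.}
$$
Thus $\rho_y(C)$ is measurable with respect to $\Mcal\cap\Ycal$. This invariant $\sig$-algebra is a common factor of $\Yb$
and of a countable self-joining of $\Zb$, and so it is trivial. Letting $C$ run over a countable generating algebra,
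we find that $\rho_y=\rho$ for a.e.\ $y$. Fix one such $y$, and let $F$ be the kernel in metric form which
Lemma \ref{model} associates to $\zeta$ on $(X,\mu_y)\times(X',\mu'_y)$.

(2) As $T^\ga$ is a Borel bijection of $Z$, the kernel $T^\ga\circ F$ is pure. As $\rho$ is invariant, its matrix
distribution is again $\rho$. Proposition \ref{Vershik}(1) now provides $S_\ga$. For $g\in G$ we have
$$
F\circ S_\ga g=T^\ga\circ F\circ g=T^\ga\circ F=F\circ S_\ga,
$$
so $S_\ga gS_\ga^{-1}\in G$. Since $F\circ S_\ga^{-1}=T^{-\ga}\circ F$, the same applies to $S_\ga^{-1}$. Hence
$S_\ga$ normalizes $G$. Finally $F\circ S_\ga S_\del=T^{\ga+\del}\circ F=F\circ S_{\ga+\del}$, so that
$S_\ga S_\del S_{\ga+\del}^{-1}\in G$.

(3) Write $h(u_1)=\Psi(M_F(\om))$ as in Proposition \ref{Vershik}(2). Consider the countable group generated by the finitary
permutations of the indices $i\ge2$ and the finitary permutations of the indices $j\ge1$. It acts, preserving the measures,
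on $\Omega_F$, on the space of matrices and on the infinite relative product, and the maps $M_F$ and $M$ are equivariant.
The function $h(u_1)$ is invariant under this group. Hence $\Psi$ is invariant $\rho$-a.e., and $\Psi(M)$ is invariant
$\tilde\la$-a.e.

Given $x_1$, which determines $y$, the pairs $(x_{i+1},x'_i)$, $i\ge1$, are independent with common law
$\mu_y\times\mu'_y$. By the Hewitt--Savage zero-one law, $\Psi(M)=h^*(x_1)$ a.e.\ for some function $h^*$.
By the definition of $\Xcal_0$, this function is $\Xcal_0$-measurable. Both pairs in the statement
have the law of $(\Psi(M),M_{11})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-affine}]
Being a factor of $\Xb$, the system $\Yb$ is foreign to $\Zb$, so Proposition \ref{main} applies. The group $G$ is compact by
Lemma \ref{compact}. By hypothesis $\Xcal_0$ and $\Xcal_0'$ are trivial. Hence, by part (3) of the proposition,
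every bounded $G$-invariant Borel function on $U$ is a.e.\ constant. Apply this to the continuous function
$u\mapsto\min(1,d(u,O))$, where $O$ is a $G$-orbit. Since $m_U$ has full support and $O$ is compact, we get $O=U$.
So $G$ is transitive on $U$, and likewise on $V$. It follows that for any $u_0\in U$ and $v_0\in V$ the maps
$k\mapsto ku_0$ and $l\mapsto lv_0$ carry Haar measure to $m_U$ and $m_V$.

For every $\ga$ and every $k\in G$ we have $\phi_\ga(ku)=\al_\ga(k)\phi_\ga(u)$ for a.e.\ $u$, and similarly for $\psi_\ga$.
By Fubini's theorem we can choose $u_0$ and $v_0$ so that for all $\ga$
$$
\phi_\ga(ku_0)=\al_\ga(k)\,a_\ga u_0,\qquad\psi_\ga(lv_0)=\al_\ga(l)\,b_\ga v_0\qquad\text{for a.e.\ }k,l\in G,
$$
where $a_\ga,b_\ga\in G$ satisfy $\phi_\ga(u_0)=a_\ga u_0$ and $\psi_\ga(v_0)=b_\ga v_0$.

Put $\tilde F(k,l)=F(ku_0,lv_0)$. For each $g\in G$ we have $\tilde F(gk,gl)=\tilde F(k,l)$ a.e. Therefore
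$\tilde F(k,l)=f(k^{-1}l)$ a.e., where $f(t)=\int_G\tilde F(g,gt)\,dg$. The map $f$ carries Haar measure to $\eta$,
and for a.e.\ $(k,l)$
\begin{align*}
T^\ga\big(f(k^{-1}l)\big)&=F\big(\phi_\ga(ku_0),\psi_\ga(lv_0)\big)\\
&=\tilde F\big(\al_\ga(k)a_\ga,\al_\ga(l)b_\ga\big)
=f\big(a_\ga^{-1}\al_\ga(k^{-1}l)b_\ga\big).
\end{align*}
This is the required identity.
\end{proof}

\section{A weakly mixing relative product of mixing systems is mixing}\label{mixing}

\begin{thm}\label{thm-mix}
Let $\Wb=\Xb\times_\Yb\Xb'$, and suppose that the action on $\Wb$ of every infinite subgroup of $\Ga$ is weakly mixing.
(For $\Ga=\Z$ this just means that $\Wb$ is weakly mixing.) If $\Xb$ and $\Xb'$ are mixing, then so is $\Wb$.
More generally, $\Wb$ is mixing along every sequence along which both $\Xb$ and $\Xb'$ are mixing.
\end{thm}

Fix a nonprincipal ultrafilter $p$ on $\Ga$. In any system $\Eb$ define the operator $J$ by the weak limit
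$$
Jf=\lim_{\ga\to p}T^\ga f .
$$
It commutes with every $T^\ga$, it does not increase the $L_\infty$ norm, and $J(f\circ\pi)=(Jf)\circ\pi$ for every
factor map $\pi$. Call $\Eb$ \emph{$p$-mixing} if $Jf=\int f$ for all $f$. A system is mixing along a sequence $\ga_k\to\infty$
if and only if it is $p$-mixing for every nonprincipal $p$ containing the set $\{\ga_k:k\in\N\}$.

Let $\Jcal(\Eb)$ be the $\sig$-algebra generated by the functions $Jf$, with $f$ bounded. It is invariant, and it is trivial
if and only if $\Eb$ is $p$-mixing. The next lemma is Parreau's; for this formulation see \cite{FMZ}.

\begin{lem}\label{Parreau}
In any system $\Eb$, every $p$-mixing factor $\Bcal$ is independent of $\Jcal(\Eb)$.
\end{lem}

\begin{proof}
We work with real functions. It suffices to show that
\begin{equation}\label{indep}
\int g\prod_{i=1}^rJf_i=\int g\cdot\int\prod_{i=1}^rJf_i
\end{equation}
whenever $|f_i|\le1$ and $g$ is bounded and $\Bcal$-measurable. We use induction on $r$, the case $r=0$ being trivial.
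We may assume that $\int g=0$ and $|g|\le1$. Let $I$ be the left side of (\ref{indep}), and fix $\ep>0$ and $N\in\N$.
Choose $\del_1,\dots,\del_N\in\Ga$ successively so that
$$
\Big|I-\int g\cdot T^{\del_s}f_r\cdot\prod_{i<r}Jf_i\Big|<\ep,\qquad
|\langle T^{\del_s}g,T^{\del_t}g\rangle|<\ep\quad(t<s).
$$
This is possible since each of the finitely many conditions on $\del_s$ defines a set in $p$; for the second one we use $Jg=0$.

For $\bar\ga=(\ga_1,\dots,\ga_{r-1})$ put $\Phi_{\bar\ga}=g\prod_{i<r}T^{\ga_i}f_i$, and write $\Lim$ for the iterated limit
$\lim_{\ga_1\to p}\cdots\lim_{\ga_{r-1}\to p}$. For any bounded functions $e,e_i$ we have
$\Lim\int e\prod_{i<r}T^{\ga_i}e_i=\int e\prod_{i<r}Je_i$. Hence
\begin{equation}\label{CS}
|I|-\ep\le\Big|\Lim\Big\langle f_r,\frac1N\sum_{s=1}^NT^{-\del_s}\Phi_{\bar\ga}\Big\rangle\Big|
\le\Lim\Big\|\frac1N\sum_{s=1}^NT^{-\del_s}\Phi_{\bar\ga}\Big\|_2 ,
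\end{equation}
and, since $\Ga$ is abelian,
$$
\Lim\big\langle T^{-\del_s}\Phi_{\bar\ga},T^{-\del_t}\Phi_{\bar\ga}\big\rangle
=\int\big(T^{-\del_s}g\cdot T^{-\del_t}g\big)\prod_{i<r}J\big(T^{-\del_s}f_i\cdot T^{-\del_t}f_i\big).
$$
By the induction hypothesis the modulus of the last integral is at most
$$
\Big|\int T^{-\del_s}g\cdot T^{-\del_t}g\Big|=|\langle T^{\del_t}g,T^{\del_s}g\rangle|,
$$
which is less than $\ep$ when $s\ne t$. So (\ref{CS}) gives $|I|\le\ep+(\ep+1/N)^{1/2}$, and $I=0$.
\end{proof}

\begin{lem}\label{foreign}
Let $\Zb$ be the factor $\Jcal(\Wb)$ of a system $\Wb$. Then every $p$-mixing system is foreign to $\Zb$.
\end{lem}

\begin{proof}
Let $\rho$ be a countable self-joining of $\Zb$, and let $\Eb$ be its relatively independent extension to a self-joining of $\Wb$.
Since $J$ is compatible with the coordinate maps $\Eb\to\Wb$, every copy of $\Zb$ is contained in $\Jcal(\Eb)$.
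So a $p$-mixing factor of $\rho$ is contained in $\Jcal(\Eb)$. By Lemma \ref{Parreau} it is independent of itself,
and therefore trivial.
\end{proof}

\begin{lem}\label{aff-mix}
Let $\Zb$ be a system which satisfies the conclusion of Theorem \ref{thm-affine}. If the action on $\Zb$ of every
infinite subgroup of $\Ga$ is weakly mixing, then $\Zb$ is mixing.
\end{lem}

\begin{proof}
By the Peter--Weyl theorem $L_2(G)=\bigoplus_{\tau\in\hat G}E_\tau$, where $E_\tau$ is the finite dimensional space spanned by the
matrix coefficients of the irreducible representation $\tau$. The unitary operator $R_\ga h=h\circ A_\ga$ maps
$E_\tau$ onto $E_{\tau\circ\al_\ga}$. Inner automorphisms act trivially on $\hat G$, so
$\tau\mapsto\tau\circ\al_\ga$ is an action of $\Ga$ on $\hat G$.

By means of $f$, identify the space of functions of mean zero in $L_2(\eta)$ with a closed subspace $\Hcal\subset L_2(G)$.
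Then $R_\ga\Hcal=\Hcal$ and $R_\ga=T^\ga$ on $\Hcal$. In particular the orthogonal projection $Q$ onto $\Hcal$ commutes with each $R_\ga$.
So $QE_\tau$ is a finite dimensional subspace of $\Hcal$ which is invariant under the stabilizer of $\tau$.
If this stabilizer is infinite, weak mixing forces $QE_\tau=0$.

Hence $\Hcal$ is contained in the closed span of those $E_\tau$ for which $\tau$ has a finite stabilizer. If $h$ and $h'$ lie
in a finite sum of such spaces, then $\langle R_\ga h,h'\rangle=0$ for all but finitely many $\ga$.
By approximation, $\langle T^\ga h,h'\rangle\to0$ for all $h,h'\in\Hcal$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mix}]
It suffices to show that if $\Xb$ and $\Xb'$ are $p$-mixing, then so is $\Wb$. Let $\Zb$ be the factor $\Jcal(\Wb)$.
By Lemma \ref{foreign}, $\Xb$ and $\Xb'$ are foreign to $\Zb$. By Theorem \ref{thm-affine} and Lemma \ref{aff-mix},
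$\Zb$ is mixing, and in particular $p$-mixing. By Lemma \ref{Parreau} it is independent of itself.
Thus $\Jcal(\Wb)$ is trivial.
\end{proof}

We can now answer Ornstein's question.

\begin{thm}\label{thm-Orn}
Let $\Xb\to\Yb$ be a relatively weakly mixing extension of transformations. If $\Xb$ is mixing, and in particular if it is
a Bernoulli shift, then the extension is relatively mixing. More generally, the extension is relatively mixing along
every sequence along which $\Xb$ is mixing.
\end{thm}

\begin{proof}
Suppose that $\Xb$ is mixing along $(n_k)$. Then $\Xb$ is weakly mixing, and by (F3) so is $\Wb=\Xb\times_\Yb\Xb$.
By Theorem \ref{thm-mix}, $\Wb$ is mixing along $(n_k)$. The expression in the definition of relative mixing does not
change when $g$ is replaced by $g-\E(g\mid\Ycal)$, so we may assume that $\E(g\mid\Ycal)=0$. Then
$\int g\otimes\bar g\,d\la=0$, and
$$
\|\E(T^{n_k}f\cdot g\mid\Ycal)\|_2^2=\int T^{n_k}(f\otimes\bar f)\cdot(g\otimes\bar g)\,d\la\longrightarrow0. \qedhere
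$$
\end{proof}

Together with Rudolph's theorem, this describes all the mixing extensions of a given transformation.

\begin{cor}
Let $\Xb$ be a weakly mixing transformation and $\Yb$ a mixing factor of $\Xb$. Then $\Xb$ is mixing if and only if
it is a relatively mixing extension of a distal extension of $\Yb$.
\end{cor}

\begin{proof}
Necessity follows from (F2) and Theorem \ref{thm-Orn}. For the converse, a weakly mixing isometric extension of a mixing
transformation is mixing \cite{Ru-85}, and mixing clearly passes to inverse limits and to relatively mixing extensions.
\end{proof}

For general $\Ga$ the result takes the following form.

\begin{cor}\label{cor-groups}
Let $\Xb$ be a mixing $\Ga$-system. An extension $\Xb\to\Yb$ is relatively mixing if and only if it is relatively weakly mixing
for the action of every infinite subgroup of $\Ga$.
\end{cor}

\begin{proof}
Let $\Wb=\Xb\times_\Yb\Xb$. If the condition holds, then by (F3) the action of each infinite subgroup on $\Wb$ is weakly mixing.
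So $\Wb$ is mixing by Theorem \ref{thm-mix}, and we conclude as in the proof of Theorem \ref{thm-Orn}.

Conversely, suppose that the extension is relatively mixing, and write $Pf=\E(f\mid\Ycal)$. For bounded $f_i,g_i$,
\begin{align*}
\int T^\ga(f_1\otimes f_2)\cdot(g_1\otimes g_2)\,d\la&=\int P(T^\ga f_1\cdot g_1)\,P(T^\ga f_2\cdot g_2)\,d\nu\\
&=\int T^\ga(Pf_1\cdot Pf_2)\cdot Pg_1\cdot Pg_2\,d\nu+o(1).
\end{align*}
Since $\Yb$ is mixing, so is $\Wb$. Hence every infinite subgroup acts ergodically on $\Wb$.
\end{proof}

\section{A weakly mixing relative product of K-systems is K}\label{Ksec}

In this section $\Ga=\Z$. Entropies may be infinite.

\begin{thm}\label{thm-Pinsker}
Let $\Yb$ be a K-system, and let $\Xb$, $\Xb'$ be extensions of $\Yb$ such that $\Wb=\Xb\times_\Yb\Xb'$ is ergodic.
Then $\Pi(\Wb)$ is a distal extension of $\Pi(\Xb)\vee\Pi(\Xb')$.
\end{thm}

We need two lemmas. The first is classical, and we give its proof to make clear that $\Db$ need not be ergodic.

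\begin{lem}\label{DxB}
Let $\Db=(D,\Dcal,m,S)$ be any transformation and $\Bb$ a K-system. Then every zero entropy factor $\Zcal$ of $\Db\times\Bb$
is contained in $\Dcal$.
\end{lem}

\begin{proof}
Let $T$ be the product transformation, $\Pcal\subset\Zcal$ a finite partition, and $\Qcal$ a finite partition of $B$.
As $\Bcal$ is independent of $\Dcal$,
$$
H\Big(\bigvee_{j=0}^{k-1}T^{-jn}\Qcal\Big)=H\Big(\bigvee_{j=0}^{k-1}T^{-jn}\Qcal\Bigm|\Dcal\Big)
\le H\Big(\bigvee_{j=0}^{k-1}T^{-jn}\Pcal\Big)+kH(\Qcal\mid\Pcal\vee\Dcal).
$$
Dividing by $k$ and letting $k\to\infty$ we get $h(T^n,\Qcal)\le H(\Qcal\mid\Pcal\vee\Dcal)$.
By the K property the left side tends to $H(\Qcal)$ as $n\to\infty$. Hence $\Bcal$ is independent of $\Zcal\vee\Dcal$.
So for $f\in L_2(\Zcal)$ the function $f-\E(f\mid\Dcal)$ is orthogonal to the indicator of every measurable rectangle,
and it vanishes.
\end{proof}

The second lemma is close to the theorem of Thomas \cite{T}. It uses the theorem of Rokhlin and Yuzvinskii \cite{R}, \cite{Y}:
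\emph{an ergodic continuous automorphism of a compact metrizable group is K}.

\begin{lem}\label{tower}
Let a compact group $L$ act continuously on a Polish space $D$, preserving a probability measure $m$.
Let $S\in\Aut(m)$, and let $\al$ be a continuous automorphism of $L$ such that $S\circ l=\al(l)\circ S$ a.e.\ for each $l\in L$.
For a closed subgroup $N$ of $L$ let $\Dcal^N$ denote the $\sig$-algebra of $N$-invariant sets.
Suppose that $\Dcal^L\subset\Zcal_0\subset\Zcal$ are factors of $(D,m,S)$, and that $\Zcal$ is ergodic and has zero entropy.
Then $\Zcal$ is a distal extension of $\Zcal_0$.
\end{lem}

\begin{proof}
\emph{Step 1: a chain of subgroups.}
Let $N$ be a closed subgroup with $\al(N)=N$. Then $\Dcal^N$ is $S$-invariant. Call $\tau\in\hat N$ \emph{periodic} if its
orbit under $\tau\mapsto\tau\circ\al$ is finite, and let $N'$ be the intersection of the kernels of the periodic representations.
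This is a closed normal subgroup of $N$, and $\al(N')=N'$. Complex conjugates of periodic representations, and irreducible
components of their tensor products, are periodic. By the Stone--Weierstrass theorem their matrix coefficients span a dense
subspace of $C(N/N')$. So the periodic representations are exactly the irreducible representations of $N/N'$.

Put $N_0=L$ and $N_{\xi+1}=N_\xi'$, and take intersections at limit ordinals. As $L$ is second countable, there is a countable
ordinal $\theta$ with $N_{\theta+1}=N_\theta$. At a limit ordinal $\xi\le\theta$ the Haar measures of the groups $N_\beta$,
$\beta<\xi$, converge weakly to that of $N_\xi$. Hence the corresponding averaging operators on $L_2(m)$ converge weakly, and
\begin{equation}\label{limit}
\Dcal^{N_\xi}=\bigvee_{\beta<\xi}\Dcal^{N_\beta}.
\end{equation}

\emph{Step 2: $\Zcal\subset\Dcal^{N_\theta}$.}
The group $N_\theta$ has no nontrivial periodic representation, so by the Peter--Weyl theorem $\al$ is ergodic on $N_\theta$.
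Thus $(N_\theta,\al)$ is K, possibly trivial. The map $(x,l)\mapsto lx$ is a factor map from $(D\times N_\theta,S\times\al)$
onto $(D,S)$. By Lemma \ref{DxB}, for $f\in L_2(\Zcal)$ the function $f(lx)$ agrees a.e.\ with a function of $x$ alone.
This function must be the $N_\theta$-invariant function $\int_{N_\theta}f(lx)\,dl$, and so $f$ is $N_\theta$-invariant.

\emph{Step 3: the successor steps have finite rank.}
Let $N=N_\xi$. For a finite $\al$-orbit $O\subset\hat N$ let $E_O\subset L_2(m)$ be the sum of the $\tau$-isotypic components,
$\tau\in O$, of the action of $N$. By Step 1 these spaces span $L_2(\Dcal^{N_{\xi+1}})$. Each $E_O$ is a closed
$S$-invariant module over $L_\infty(\Dcal^N)$.

The conditional measures of $m$ over $\Dcal^N$ are the invariant measures on the $N$-orbits. On each orbit, the part of $L_2$
corresponding to $O$ has dimension at most $q=\sum_{\tau\in O}(\dim\tau)^2$. Applying the Gram--Schmidt process fiberwise
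to a dense sequence in $E_O$, we get $h_1,\dots,h_q\in E_O$ whose nonzero restrictions to a.e.\ orbit form an orthonormal
basis of that part. These functions generate $E_O$ as a module. Since $S$ preserves $E_O$ and $\Dcal^N$, the functions
$h_i\circ S$ have the same property. Therefore the vector $h=(h_1,\dots,h_q)$ satisfies
\begin{equation}\label{unitary}
h\circ S=\Theta\,h,
\end{equation}
where $\Theta$ is a $\Dcal^N$-measurable function with values in the unitary $q\times q$ matrices.

\emph{Step 4: conclusion.}
By (F2) there is a factor $\Zcal_1$, with $\Zcal_0\subset\Zcal_1\subset\Zcal$, which is distal over $\Zcal_0$ and over which
$\Zcal$ is relatively weakly mixing. Put $\Ccal_\xi=\Zcal_1\vee\Dcal^{N_\xi}$. We show by induction on $\xi\le\theta$ that
\begin{equation}\label{ind}
\E(f\mid\Ccal_\xi)=\E(f\mid\Zcal_1)\qquad\text{for all }f\in L_\infty(\Zcal).
\end{equation}
This holds for $\xi=0$, as $\Ccal_0=\Zcal_1$. It passes to limit ordinals by (\ref{limit}) and the martingale theorem.

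Assume it for $\xi$, and let $\kappa$ be the relative product of $m$ with itself over $\Ccal_\xi$. By (\ref{ind}), the restriction
of $\kappa$ to $\Zcal\otimes\Zcal$ is the relative product over $\Zcal_1$, which is ergodic. Take $f\in L_\infty(\Zcal)$ with
$\E(f\mid\Zcal_1)=0$. The ergodic averages of $f\otimes\bar f$ then tend to zero $\kappa$-a.e., and they are uniformly bounded.
Let $h$ be as in Step 3. The function $\langle h(x),h(x')\rangle$ is $\kappa$-integrable. It is $S\times S$-invariant by
(\ref{unitary}), because $\Theta(x)=\Theta(x')$ for $\kappa$-a.e.\ $(x,x')$. So in the next integral we may replace
$f\otimes\bar f$ by its ergodic averages, and we obtain
$$
\sum_{i=1}^q\|\E(fh_i\mid\Ccal_\xi)\|_2^2=\int f(x)\overline{f(x')}\,\langle h(x),h(x')\rangle\,d\kappa=0 .
$$
As $O$ is arbitrary, $\int f\,c\,e\,dm=0$ for all $c\in L_\infty(\Ccal_\xi)$ and $e\in L_2(\Dcal^{N_{\xi+1}})$.
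That is, $\E(f\mid\Ccal_{\xi+1})=0$, and the induction is complete.

By Step 2, $\Zcal\subset\Ccal_\theta$. So (\ref{ind}) for $\xi=\theta$ says that $\Zcal=\Zcal_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Pinsker}]
Let $\zeta:\Wb\to\Zb$ be the Pinsker factor. Countable self-joinings of $\Zb$ have zero entropy. Hence $\Yb$ is foreign to $\Zb$, and
in the notation of Section \ref{affine} we have $\Xcal_0\subset\Pi(\Xb)$ and $\Xcal'_0\subset\Pi(\Xb')$.

Apply Proposition \ref{main}. Let $D=U\times V$, $m=m_U\times m_V$ and $S=S_1$. Let $L=G\times G$ act on $D$ by
$(g,g')(u,v)=(gu,g'v)$, and put $\al=\al_1\times\al_1$. Then $S\circ l=\al(l)\circ S$ for $l\in L$, and $F$ is a factor map from $(D,m,S)$
onto $\Zb$. Let $\Zcal$ be the corresponding $\sig$-algebra on $D$, and let $\Zcal_0\subset\Zcal$ correspond to
the factor $\Pi(\Xb)\vee\Pi(\Xb')$ of $\Zb$. By Lemma \ref{tower} it remains to check that $\Dcal^L\subset\Zcal_0$.

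The $\sig$-algebra $\Dcal^L$ is generated by the bounded $G$-invariant Borel functions of $u$ and those of $v$.
Let $h$ be such a function of $u$, and let $h^*$ be given by Proposition \ref{main}(3). Since $h^*$ is $\Pi(\Xb)$-measurable,
$h^*(x)=h^\circ(\zeta(x,x'))$ a.e., where $h^\circ$ is a Borel function on $Z$ measurable with respect to the factor $\Pi(\Xb)$ of $\Zb$.
The equality of laws in Proposition \ref{main}(3) gives $h(u)=h^\circ(F(u,v))$ a.e. So $h$ is $\Zcal_0$-measurable.
The functions of $v$ are treated in the same way.
\end{proof}

The next theorem answers the question of Glasner, Thouvenot and Weiss.

\begin{thm}\label{thm-K}
Let $\Xb$ and $\Xb'$ be K-systems with a common factor $\Yb$.
\begin{enumerate}
\item
If $\Xb\times_\Yb\Xb'$ is ergodic, then its Pinsker factor is distal.
\item
If $\Xb\times_\Yb\Xb'$ is weakly mixing, then it is K.
\item
If $\Xb\times_\Yb\Xb$ is ergodic, then it is K.
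\end{enumerate}
\end{thm}

\begin{proof}
A factor of a K-system is K, so (1) is a case of Theorem \ref{thm-Pinsker}. A weakly mixing distal system is trivial,
and this gives (2). Part (3) follows from (2) and (F3).
\end{proof}

\begin{cor}\label{orders}
If $\Xb$ is K and $\Xb\to\Yb$ is relatively weakly mixing, then the extension is relatively mixing of all orders. That is, for all
$f_1,\dots,f_k\in L_\infty(\mu)$,
$$
\Big\|\E\Big(\prod_{i=1}^kT^{n_i}f_i\Bigm|\Ycal\Big)-\prod_{i=1}^k\E(T^{n_i}f_i\mid\Ycal)\Big\|_2\to0
\quad\text{as }\min_{i\ne j}|n_i-n_j|\to\infty .
$$
\end{cor}

\begin{proof}
The difference is multilinear in the $f_i$, and it vanishes when all of them are $\Ycal$-measurable. So we may assume that
$\E(f_j\mid\Ycal)=0$ for some $j$. The square of the norm is then $\int\prod_iT^{n_i}(f_i\otimes\bar f_i)\,d\la$.
The system $\Xb\times_\Yb\Xb$ is K, hence mixing of all orders. So this integral tends to
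$\prod_i\|\E(f_i\mid\Ycal)\|_2^2=0$.
\end{proof}

\begin{rmk}
In general relative mixing does not imply relative mixing of higher order \cite{dR}.
According to the recent preprint \cite{OAI}, every mixing transformation is mixing of all orders.
Granting this result, Theorem \ref{thm-mix} and the proof just given extend Corollary \ref{orders} to every mixing transformation $\Xb$.
Nothing else in this paper depends on \cite{OAI}.
\end{rmk}

\section{The results are sharp}\label{examples}

We show first that the conclusion of Theorem \ref{thm-affine} cannot be improved.

\begin{prop}\label{all-affine}
For every affine transformation $A$ of a compact group $G$, there is a relative product of two Bernoulli shifts which is
isomorphic to the product of a Bernoulli shift with $(G,A)$. Consequently, a zero entropy transformation is a factor of a relative
product of two K-systems if and only if it is a factor of an affine transformation of a compact group.
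\end{prop}

\begin{proof}
After changing $\al$ by an inner automorphism we can write $A(g)=\al(g)b$. Let each of $\Xb$, $\Xb'$ and $\Yb$ be the shift on $G^\Z$
with Haar measure, and define
$$
\pi(x)_n=x_{n+1}\,\al(x_n)^{-1},\qquad\pi'(x')_n=x'_{n+1}\,A(x'_n)^{-1}.
$$
The maps $x\mapsto(\pi(x),x_0)$ and $x'\mapsto(\pi'(x'),x'_0)$ are measure preserving bijections from $G^\Z$ onto $G^\Z\times G$.
So in the relative product, $w=x_0^{-1}x'_0$ is Haar distributed and independent of $x$, and the pair $(x,w)$ determines $x'$.
The equation $\pi(x)_0=\pi'(x')_0$ gives $x_1^{-1}x'_1=\al(x_0)^{-1}\al(x_0')b=A(w)$. This proves the first assertion.
The second follows from it and from Theorem \ref{thm-affine}.
\end{proof}

Taking $A$ to be an irrational rotation, we see that weak mixing cannot be replaced by ergodicity in
Theorems \ref{thm-mix} and \ref{thm-K}(2).

Next we settle Ornstein's question for all countably infinite abelian groups. For $\Z^d$ with $d\ge2$ the answer is opposite to the one for $\Z$.

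\begin{prop}
The following conditions on $\Ga$ are equivalent.
\begin{enumerate}
\item
For every mixing $\Ga$-system $\Xb$, each relatively weakly mixing extension $\Xb\to\Yb$ is relatively mixing.
\item
This holds when $\Xb$ is the Bernoulli shift on $\Z_2^\Ga$, where $\Z_2=\Z/2\Z$.
\item
Every infinite subgroup of $\Ga$ has finite index.
\end{enumerate}
\end{prop}

\begin{proof}
Weak mixing passes to subgroups of finite index. So (3) implies (1), by (F3) and Corollary \ref{cor-groups}. Clearly (1) implies (2).

Suppose that $\Lambda$ is an infinite subgroup of infinite index. Let $N\cong\Z_2^{\Ga/\Lambda}$ be the group of
$\Lambda$-invariant points of $X=\Z_2^\Ga$, and let $Y=X/N$. The map $(x,x')\mapsto(x,x'-x)$ identifies
$\Xb\times_\Yb\Xb$ with the product of $\Xb$ and $N$. Now $N$ is a Bernoulli shift of the infinite group $\Ga/\Lambda$,
so this product is ergodic. But $\Lambda$ acts trivially on $N$, and by Corollary \ref{cor-groups} the extension is not relatively mixing.
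\end{proof}

Our last examples are built from a random walk in a random scenery.

\begin{exa}
Let $\Bb$ be an ergodic transformation and let $\varphi:B\to\{-1,1\}$ have mean zero. Denote by $s_n(b)$, $n\in\Z$, the cocycle
generated by $\varphi$. Assume that the map $(b,j)\mapsto(Tb,j+\varphi(b))$ of $B\times\Z$ is ergodic. Then a.e.\ walk $(s_n(b))$
visits every integer.

Let $\Xb$ be the product of $\Bb$ with the shift $S$ on $\Z_2^\Z$, and write its points as $(b,c)$. Let $\Ycal$ be the invariant
$\sig$-algebra generated by $b$ and by the functions $\ch_{\{s_m=s_n\}}\cdot(c_m+c_n)$, $m,n\in\Z$. Given $\Ycal$, the sequence $c$ is
uniformly distributed on a coset of the group $\{(\sig_{s_n(b)})_{n\in\Z}:\sig\in\Z_2^\Z\}$. So in $\Wb=\Xb\times_\Yb\Xb$ we have
$c'_n=c_n+\sig_{s_n(b)}$, for a unique $\sig$ which is Haar distributed and independent of $(b,c)$. Hence
$$
\Wb\cong(\Z_2^\Z,S)\times\Rb,\qquad\text{where}\quad R(b,\sig)=(Tb,S^{\varphi(b)}\sig).
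$$

If $f$ is a bounded $R$-invariant function, then $(b,j)\mapsto f(b,S^j\,\cdot)$ is an invariant $L_2$-valued function on $B\times\Z$.
It is therefore constant, and since $S$ is ergodic, $f$ is constant. So $\Rb$ and $\Wb$ are ergodic, and $\Xb\to\Yb$ is relatively weakly
mixing. The same argument with $S\times S$ shows that $\Rb\to\Bb$ is relatively weakly mixing.
In $N$ steps the walk visits only $o(N)$ sites, so $h(\Rb)=h(\Bb)$. We make two choices of $\Bb$.

\smallskip

(a) Let $\Bb$ be the $2$-shift and $(s_n)$ the simple random walk. Then $\Xb$ is the $4$-shift, and $\Yb$ has full entropy, since
$2h(\Xb)-h(\Yb)=h(\Wb)=h(\Xb)$. The system $\Rb$ is the $T,T^{-1}$ transformation, which is not loosely Bernoulli \cite{K}.
Factors of loosely Bernoulli systems are loosely Bernoulli \cite{ORW}. Thus \emph{an ergodic relative square of a Bernoulli shift, although
always K, need not be loosely Bernoulli}, let alone Bernoulli.

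Moreover, for $g=(-1)^{c_0}$ we have $\E(g\mid\Ycal)=0$ and
$$
|\E(T^ng\cdot g\mid\Ycal)|=\ch_{\{s_n=0\}} .
$$
By recurrence, this equals $1$ infinitely often at almost every point. So the convergence in Theorem \ref{thm-Orn} need not hold almost everywhere.
In other words, the theorem fails for the stronger, pointwise notion of relative mixing studied in \cite{Ru-04}.

\smallskip

(b) Let $\Bb$ be an irrational rotation of $[0,1)$ and $\varphi=\ch_{[0,1/2)}-\ch_{[1/2,1)}$. The ergodicity assumption holds by \cite{C-K}.
Now $\Pi(\Xb)=\Bb$, while $\Pi(\Wb)=\Rb$ is a nontrivial relatively weakly mixing extension of $\Bb$.
So in Theorem \ref{thm-Pinsker} the assumption that $\Yb$ is K cannot be omitted.
\end{exa}

We do not know whether there is a spectral counterpart of Theorems \ref{thm-mix} and \ref{thm-K}.

\begin{prob}
Suppose that $\Xb$ has Lebesgue spectrum and that $\Xb\times_\Yb\Xb$ is ergodic. Must $\Xb\times_\Yb\Xb$ have Lebesgue spectrum?
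\end{prob}

\end{document}
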